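# A binary cubic form of large discriminant represents 1 at most five times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an irreducible integral binary cubic form. We prove that $F(x,y)=1$ has at most five integer solutions if the discriminant of $F$ is sufficiently large. This is optimal, and it proves the conjecture of Nagell, Pethő and Lippok for all but finitely many classes of forms. The best previous bound for large positive discriminant was seven.

## 1. Introduction

Let $F\in\mathbb Z[x,y]$ be an irreducible cubic form of discriminant $D$, and let $N_F$ be the number of integer solutions of $F(x,y)=1$. Delone and Nagell proved that $N_F\le5$ when $D<0$. For $D>0$ the following bounds are known.

- Evertse [E] proved $N_F\le12$, and Bennett [B] proved $N_F\le10$.
- Okazaki [O] proved $N_F\le7$ for $D>5.65\cdot10^{65}$. Akhtari [A2] lowered the threshold to $1.4\cdot10^{57}$.

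A conjecture of Nagell, refined by Pethő and Lippok, asserts that $N_F\le5$ whenever $D>361$. Bennett and Ghadermarzi [BG] describe its history and verify it for $D\le10^7$.

**Theorem 1.** *There is an absolute constant $D_0$ such that $N_F\le5$ whenever $D>D_0$.*

The bound is sharp. For $t\ge2$, the form $x^3-t^2xy^2+y^3$ has discriminant $4t^6-27$ and takes the value $1$ at $(1,0)$, $(0,1)$, $(\pm t,1)$ and $(1,t^2)$.

There are finitely many $\mathrm{GL}_2(\mathbb Z)$-classes of each discriminant, so only finitely many classes have $N_F\ge6$. Applying this to index forms shows that all but finitely many orders in cubic fields have at most five generators as a ring, up to $\alpha\mapsto\pm\alpha+n$. We do not obtain a numerical value of $D_0$, so the exact threshold $361$ remains open.

**Method.** We start from the Thue–Siegel method as used by Akhtari [A1], following [E, B]. One diagonalizes the form by complex conjugate resolvent forms and compares two solutions using Padé approximants to a binomial function. Here this shows that, of two solutions near the same root, the smaller has logarithmic size $O(\log D)$. Together with Okazaki's geometry of the unit lattice, it leaves two possible configurations of six solutions.

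If all six solutions have logarithmic size $O(\log D)$, they satisfy multiplicative relations with bounded exponents. A second-order expansion rules this out (§5).

Otherwise their sizes lie on several scales, and we use the many-variable form of the Thue–Siegel principle due to Vojta and Rémond (§§6–7). Six points on a curve in $\mathbb G_m^2$ depend on six parameters, and lying in a coset of a rank-two group imposes six equations. This count is why the argument works for six solutions. Related height bounds in tori appear in [M] and, for one-parameter families, in [AMZ].

## 2. Coordinates

Suppose that Theorem 1 is false. Fix a sequence of forms with $D\to+\infty$, each with six distinct solutions. All asymptotic notation refers to this sequence, and we pass to subsequences freely. Put $\ell=\frac12\log D$, and let $h$ be the absolute logarithmic Weil height.

After a unimodular substitution, $F=\prod_{i=1}^3(x-\theta_iy)$, where the $\theta_i$ are the real conjugates of a cubic algebraic integer $\theta$. Read root indices modulo $3$. To a solution $(x,y)$ attach
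$$u_i=(\theta_{i+1}-\theta_{i+2})(x-\theta_iy),\qquad P=[u_1:u_2:u_3].$$
Then $\sum u_i=0$ and $|u_1u_2u_3|=e^\ell$. A field automorphism that permutes the roots by $\sigma$ sends $u_i$ to $\operatorname{sgn}(\sigma)u_{\sigma(i)}$. Distinct solutions are not proportional, so
$$|u_iu'_{i+1}-u_{i+1}u'_i|=e^\ell|xy'-x'y|\ge e^\ell.\tag{1}$$

Let $V=\mathbb R^3/\mathbb R(1,1,1)$, with standard generators $e_1,e_2,e_3$ of sum zero. Put
$$f_i=\tfrac12(e_{i+2}-e_{i+1}),\qquad \phi_i\Big(\sum c_ke_k\Big)=c_{i+2}-c_{i+1}.$$
Then $\phi_1+\phi_2+\phi_3=0$, and every $v\in V$ satisfies
$$v=\tfrac12\big(\phi_{i+1}(v)-\phi_{i+2}(v)\big)e_i+\phi_i(v)f_i.\tag{2}$$

The *logarithmic point* of a solution is $p=-\sum\log|u_k|\,e_k$. The solution has *type $i$* if $|u_i|$ is minimal, with ties broken arbitrarily. In that case
$$p=Te_i+\delta f_i,\qquad T=\log\frac{|u_{i+1}u_{i+2}|^{1/2}}{|u_i|}\ge0,\qquad\delta=\log\Big|\frac{u_{i+1}}{u_{i+2}}\Big|.$$
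Since $|u_i|=\big||u_{i+1}|-|u_{i+2}|\big|$,
$$2\sinh(|\delta|/2)=e^{-T}.\tag{3}$$
In particular $|\delta|\asymp e^{-T}$. With $L=\max|u_k|$ we have $|u_i|\asymp Le^{-T}$ and
$$3\log L=T+\ell+O(1),\qquad T/6\le h(P)\le\log L.\tag{4}$$

The left side of (1) is $O(LL')$. It is $O(LL'e^{-T})$ if both solutions have type $i$ and $T\le T'$. Hence any two distinct solutions satisfy
$$T+T'\ge\ell-O(1),\tag{5}$$
and two of the same type with $T\le T'$ satisfy
$$T'\ge2T+\ell-O(1).\tag{6}$$

Let $\Gamma\subset\Gamma_K\subset V$ be the logarithmic unit lattices of $\mathbb Z[\theta]$ and of $K=\mathbb Q(\theta)$. All logarithmic points of solutions lie in one coset of $\Gamma$. The discriminant of a unit $\epsilon\ne\pm1$ of $\mathbb Z[\theta]$ is a nonzero multiple of $D$, so $8\max|\epsilon_i|^3\ge e^\ell$. Thus nonzero vectors of $\Gamma$ have length $\gg\ell$, and
$$\operatorname{covol}\Gamma\gg\ell^2.\tag{7}$$

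## 3. The hypergeometric step

**Proposition 2.** *If two distinct solutions have the same type and $T\le T'$, then $T=O(\ell)$.*

*Proof.* Otherwise we may assume that $\ell=o(T)$ and that the type is $1$. By (6) we may also assume that $\kappa=T'/T$ tends to a limit $\kappa_\infty\in[2,\infty]$.

Let $\rho$ be a primitive cube root of unity, and define
$$\xi=u_1+\rho u_2+\rho^2u_3,\qquad\eta=-\bar\xi,\qquad w=\eta/\xi.$$
Then $\xi^3-\eta^3=27u_1u_2u_3$, $\xi-\eta=3u_1$ and $|\xi|\asymp L$. So $|w|=1$ and $|1-w|\asymp|1-w^3|\asymp e^{-T}$. The same holds for the primed quantities.

Every field automorphism sends $(\xi,\eta,\xi',\eta')$ to
$$\pm(\zeta\xi,\ \zeta^{-1}\eta,\ \zeta\xi',\ \zeta^{-1}\eta'),\qquad\zeta^3=1,\tag{8}$$
or to the complex conjugate of such a vector. Hence $h(w)\le\log|\xi|$. Also, all conjugates of $1-w^3$ have the same modulus, so $3h(w)\ge T-O(1)$. Using (4), we obtain
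$$h(w)\sim T/3,\qquad h(w')\sim T'/3.\tag{9}$$

For $n\ge2$ put $r=\lfloor n/2\rfloor$ and $s=n-1-r$. The classical Padé polynomials
$$A_n(X)=\sum_{k=0}^r\binom{s+\frac13}{k}\binom{r-\frac13}{r-k}X^k,\qquad B_n(X)=\sum_{k=0}^s\binom{r-\frac13}{k}\binom{s+\frac13}{s-k}X^k$$
have the property that $(1-X)^n$ divides $A_n(X^3)-XB_n(X^3)$. The coefficients of $9^nA_n$ and $9^nB_n$ are integers of size $e^{O(n)}$. The quotient by $(1-X)^n$ therefore also has coefficients of size $e^{O(n)}$. Put
$$\Sigma_n=w'A_n(w^3)-wB_n(w^3).$$

The polynomial $A_nB_{n+1}-A_{n+1}B_n$ has degree exactly $n$ and is divisible by $(1-X)^n$. Since $w^3\ne1$, the numbers $\Sigma_n$ and $\Sigma_{n+1}$ cannot both vanish.

We have $|\Sigma_n|\le e^{O(n)}(e^{-T'}+e^{-nT})$. With $d_n=\lfloor3n/2\rfloor$, the number $9^n\xi^{d_n}\xi'\Sigma_n$ is an algebraic integer. By (8), all its conjugates have the same modulus. If $\Sigma_n\ne0$, this modulus is at least $1$, so
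$$3\min(T',nT)\le d_nT+T'+O(n\ell).$$
Thus there is $\varepsilon\to0$, independent of $n$, such that
$$\Sigma_n=0\quad\text{whenever}\quad \tfrac12d_n+\varepsilon n<\kappa<3n-d_n-\varepsilon n.\tag{10}$$

If $\kappa\ge4$ and $\varepsilon$ is small, (10) applies to both $n=\lfloor\kappa\rfloor$ and $n=\lfloor\kappa\rfloor+1$. This is impossible, so $\kappa_\infty\le4$. Three cases remain.

- If $2\le\kappa_\infty<3$, then $\Sigma_2=0$, that is, $w'=3w/(2+w^3)$. Hence $h(w')=3h(w)+O(1)$, and (9) gives $\kappa_\infty=3$.
- If $3\le\kappa_\infty<4$, then $\Sigma_3=0$, that is, $w'=w(2+w^3)/(1+2w^3)$. Hence $h(w')=4h(w)+O(1)$, and $\kappa_\infty=4$.
- If $\kappa_\infty=4$, then $\Sigma_3=\Sigma_4=0$.

Each case is contradictory. ∎

## 4. The two configurations

We may assume that each of the six solutions has constant type and that $t=\lim T/\ell\in[0,\infty]$ exists. Call a solution *central* if $t=0$, *small* if $t<\infty$, and *large* if $t=\infty$. By (5), at most one solution is central.

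We use the following consequence of the Baker–Wüstholz theorem [BW]. Let $\alpha_1,\alpha_2,\alpha_3$ be positive elements of a real number field of degree at most $6$. Let $n_k$ be integers with $|n_k|\le B$, where $B\ge3$. If $\Lambda=\sum n_k\log\alpha_k\ne0$, then
$$-\log|\Lambda|\ll\log B\prod_k\max(1,h(\alpha_k)).$$

Part (a) of the next lemma is Okazaki's argument.

**Lemma 3.** *(a) At most two noncentral solutions have the same type.*

*(b) Far enough along the sequence, no two of the six points $P$ differ by a permutation of coordinates.*

*Proof.* Put $R=\operatorname{covol}\Gamma_K$. Landau's regulator bound gives $\log R\ll\ell$. A reduced basis $\gamma_1,\gamma_2$ of $\Gamma_K$ satisfies $|\gamma_k|\gg1$ and $|\gamma_1||\gamma_2|\ll R$.

Take two noncentral solutions of type $i$ with $T<T'$. Then $p'-p=n_1\gamma_1+n_2\gamma_2$ with integers $n_k\ll T'$, and
$$0\ne\delta'=\delta+n_1\phi_i(\gamma_1)+n_2\phi_i(\gamma_2).$$
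This is a linear form in logarithms of numbers of heights $O(T)$, $O(|\gamma_1|)$ and $O(|\gamma_2|)$. Hence $T'\ll RT\log T'$. It follows that $\log T'\ll T$, and so
$$T'e^{-T}\ll RT^2e^{-T}=o(R).\tag{11}$$

(a) Three noncentral solutions of one type, with $T<T'<T''$, give a triangle in $V$ whose area is a constant multiple of
$$|(T''-T')\delta-(T''-T)\delta'+(T'-T)\delta''|.$$
By (3) and (6), this is $\asymp T''e^{-T}$. By (11), the area is positive and $o(R)$. That is impossible for three points in a coset of $\Gamma_K$.

(b) Suppose that $P'$ is a permutation of $P$. Then $u_i'=\pm u_{\pi(i)}$, and $\pi\ne1$ by (1). Since each $u_i'/u_i$ is a unit, some ratio $u_k/u_i$ with $k\ne i$ is a unit. By conjugation, all these ratios are units.

The numbers $u_i^3/(u_1u_2u_3)$ are then the conjugates of a unit of $K$, so $3p\in\Gamma_K$. Thus all six logarithmic points lie in $\frac13\Gamma_K$.

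Now choose two noncentral solutions of the same type, with $T<T'$. Their points and the origin span a triangle of area $\asymp|T'\delta-T\delta'|\asymp T'e^{-T}$. This again contradicts (11). ∎

After renumbering the roots, we can label the solutions by a set $J$, with a distinguished subset $J_0$, in one of two ways:

- **Case I:** $J=\{1,1',2,2',3,3'\}$ and $J_0=\{1,2,3\}$.
- **Case II:** $J=\{0,1,1',2,2',3\}$ and $J_0=\{0,1,2\}$.

Here $0$ is central, while $i$ and $i'$ are noncentral of type $i$ with $T_i<T_{i'}$. By Proposition 2, the members of $J_0$ are small. By (6), $t_{i'}\ge2t_i+1$.

For small $j$, put $q_j=\lim p_j/\ell$. This equals $t_je_i$ if $j$ has type $i$. The three points $q_k$ with $k\in J_0$ are affinely independent. By (7), the differences of the corresponding $p_k$ generate a sublattice of bounded index in $\Gamma$. We may assume that this index is a constant $n_0$. Then, for all $j\in J$,
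$$p_j=\sum_{k\in J_0}\beta_{jk}p_k,\qquad\sum_k\beta_{jk}=1,\qquad n_0\beta_{jk}\in\mathbb Z.\tag{12}$$

For small $j$ the $\beta_{jk}$ are bounded, so we may assume they are constant. Hence for each form there is an affine map $\Phi:V\to V$ with
$$\Phi(q_j)=p_j\quad\text{for every small }j.\tag{13}$$

**Lemma 4.** *In Case II, if $1'$ is small then $P_0\to[-2:1:1]$. If $2'$ is small then $P_0\to[1:-2:1]$. In particular, $1'$ and $2'$ are not both small.*

*Proof.* Suppose that $1'$ is small. Since $q_0=0$ is an affine combination of $q_1$ and $q_{1'}$, (13) gives $|\phi_1(p_0)|\ll e^{-T_1}$. By (3), the central solution cannot have type $1$. Its coordinates therefore satisfy $|u_2/u_3|\to1$ and $|u_2+u_3|\ge\min(|u_2|,|u_3|)$. Hence $u_2/u_3\to1$. The argument for $2'$ is the same. ∎

## 5. The six solutions cannot all be small

Suppose that they are all small. By Lemma 4 we are in Case I. Define affine functions $\mathcal T_i$ and $g_i$ of a real variable $s$ by
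$$\Phi(se_i)=\mathcal T_i(s)e_i+g_i(s)f_i.$$
At $s=t_i$ and $s=t_{i'}$, their values are the $T$ and $\delta$ of the corresponding solutions.

Put $b_i=g_i(0)=\phi_i(\Phi(0))$. Then
$$b_1+b_2+b_3=0,\qquad b_i=\alpha_i\delta_i-(\alpha_i-1)\delta_{i'},\qquad\alpha_i=\frac{t_{i'}}{t_{i'}-t_i}\in(1,2).\tag{14}$$

There is a real number $\tau$, depending on the form, such that for all $i$ and $s$,
$$\mathcal T_i(s)=s\tau+\tfrac12\big(g_{i+1}(-s)-g_{i+2}(-s)\big).\tag{15}$$
Indeed, the constant terms agree by (2). For the slopes, apply the linear part of $\Phi$ to $e_1+e_2+e_3=0$. This shows that the slope of $\mathcal T_i+\frac12(g_{i+1}-g_{i+2})$ is independent of $i$, and we call it $\tau$.

The coefficients of each $g_i$ tend to zero. Hence $\tau\to\infty$ and $|\delta_j|\sim e^{-t_j\tau}$ for all $j\in J$. In particular $b_i\sim\alpha_i\delta_i$. We may assume that each $\delta_j$ has constant sign.

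By (14), a signed sum of the $\alpha_i$ over the indices with minimal $t_i$ vanishes. Since $1<\alpha_i<2$, there are exactly two such indices, and their $\alpha_i$ are equal. After a cyclic renumbering,
$$t_1=t_2=:t<t_3,\qquad t_{1'}=t_{2'}=:t',\qquad\alpha_1=\alpha_2=:\alpha,\qquad\delta_1\sim-\delta_2.$$

Put $\sigma(s)=g_1(s)+g_2(s)$, so that $\sigma(-s)=-2b_3-\sigma(s)$. Since $g_3(t_{3'})=o(b_3)$, for fixed $s$ we have $g_3(-s)=(1+s/t_{3'}+o(1))b_3$. Thus (15) gives
$$\mathcal T_1(s)-\mathcal T_2(s)=-\big(2+s/t_{3'}+o(1)\big)b_3-\tfrac12\sigma(s).$$

Let $s\in\{t,t'\}$, and suppose that $g_1(s)$ and $g_2(s)$ have opposite signs. By (3) and the mean value theorem,
$$\sigma(s)=-(1+o(1))\,g_1(s)\big(\mathcal T_1(s)-\mathcal T_2(s)\big).$$
Combining the last two formulas, we get
$$\sigma(s)\sim(2+s/t_{3'})\,g_1(s)\,b_3.\tag{16}$$

This applies to $s=t$. By (14), $-b_3=\alpha\sigma(t)-(\alpha-1)\sigma(t')$, so
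$$(\alpha-1)\sigma(t')=b_3\big(1+(2+t/t_{3'})b_1+o(b_1)\big).\tag{17}$$
In particular, (16) fails for $s=t'$, so $\delta_{1'}$ and $\delta_{2'}$ have the same sign. Comparing leading terms in (17) now gives
$$t_3=t',\qquad\alpha_3=2(\alpha-1).$$

We compare the next terms. Up to errors $o(b_1)$, the values $g_1(-t')$, $g_2(-t')$, $g_3(-t')$ are $2b_1$, $-2b_1$, $0$. By (15),
$$T_{1'}=t'\tau-b_1+o(b_1),\quad T_{2'}=t'\tau-b_1+o(b_1),\quad T_3=t'\tau+2b_1+o(b_1).$$
Also $\delta_{3'}/\delta_3=o(b_1)$, because $t_{3'}-t_3>t$. So (3) and (14) give
$$|\sigma(t')|=2e^{-t'\tau}\big(1+b_1+o(b_1)\big),\qquad|b_3|=\alpha_3e^{-t'\tau}\big(1-2b_1+o(b_1)\big).$$
Substitute these into (17). Since $b_1\ne0$, we obtain $1=-2+(2+t/t_{3'})$, that is, $t_{3'}=t$. This contradicts $t_{3'}>t_3>t$.

**Therefore at least one solution is large.**

## 6. Relations between points of very different heights

This section does not depend on the sequence of forms. We use the following case of Rémond's generalized Vojta inequality [R], in the version for distinct factors proved by Dill [Di, Theorem 1.1].

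**Theorem 5 (Rémond, Dill).** *Fix $m\ge2$ and irreducible positive-dimensional varieties $X_1,\dots,X_m$, each closed in a projective space over $\overline{\mathbb Q}$. Fix a nonempty open subset $U$ of $X=\prod X_\mu$ and an integer $\nu\ge1$. There is a constant $c>0$ with the following property.*

*Let $a=(a_1,\dots,a_m)$ be positive integers. Let $\mathcal X$ be an irreducible projective variety with a morphism to $X$ that is an isomorphism over $U$. Write $\mathcal N_a$ for the pull-back of $\mathcal O(a_1,\dots,a_m)$. Let $\mathcal M$ be a nef and $\mathcal P$ a very ample line bundle on $\mathcal X$, and let $x\in U(\overline{\mathbb Q})$. Assume:*

1. *There are injections $\mathcal P\to\mathcal N_a^{k_1}$ and $\mathcal P\otimes\mathcal M^{-1}\to\mathcal N_a^{k_2}$, with $1\le k_1,k_2\le\nu$, that are isomorphisms on $U$.*
2. *A family $\Xi$ of sections of $\mathcal P$ defines a closed embedding, and a family $Z$ of at most $\nu$ sections generates $\mathcal P\otimes\mathcal M^{-1}$. The injections send all these sections to monomials in the homogeneous coordinates.*
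3. *For every product $Y=\prod Y_\mu$ of irreducible subvarieties with $x\in Y$, the closure $\mathcal Y$ of $Y\cap U$ in $\mathcal X$ satisfies*
$$\mathcal M^{\dim Y}\cdot\mathcal Y\ \ge\ \nu^{-1}\prod_\mu(\deg Y_\mu)^{-\nu}a_\mu^{\dim Y_\mu}.$$
4. *We have $a_\mu\ge c\,a_{\mu+1}$ for $\mu<m$, and $h(x_\mu)\ge c$ for all $\mu$.*

*Then $\sum_\mu a_\mu h(x_\mu)\le c\,\big(h(\Xi(x))-h(Z(x))\big)$.*

Let $G\subset\mathbb P^2$ be the torus $u_1u_2u_3\ne0$, with coordinates $u_1/u_3$ and $u_2/u_3$. Its Lie algebra is $V_{\mathbb C}=V\otimes\mathbb C$. Let $\overline C$ be the line $u_1+u_2+u_3=0$, and put $C=\overline C\cap G$.

We regard tangent spaces of subvarieties of $G^6$ as subspaces of $V_{\mathbb C}^6$, by translation. A real $3\times6$ matrix defines a linear map $V_{\mathbb C}^6\to V_{\mathbb C}^3$. An integer matrix also defines a homomorphism $G^6\to G^3$.

Fix a partition of the six indices into nonempty sets $I_1,\dots,I_m$, with $m\ge2$. Fix a compact box $\mathcal K$ of real $3\times6$ matrices, with rational vertices. Call $x\in C^6(\overline{\mathbb Q})$ *nondegenerate* if the following holds:

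> For every $N\in\mathcal K$ and every product $Y=\prod Y_\mu\ni x$ of irreducible subvarieties $Y_\mu\subset C^{I_\mu}$, the map $N$ is injective on the tangent space of $Y$ at some smooth complex point.

**Proposition 6.** *There is a constant $c>0$, depending only on $\mathcal K$ and the partition, with the following property. Let $x$ be nondegenerate, with $\sum_{j\in I_\mu}h(x_j)\ge c$ for every $\mu$. Let $a_\mu$ be positive integers with $a_\mu\ge c\,a_{\mu+1}$. Let $M$ be an integer matrix obtained from some $N\in\mathcal K$ by multiplying the columns in $I_\mu$ by $a_\mu$, for each $\mu$. Then $M(x)\ne1$.*

*Proof.* **Step 1: the line bundles.** Take $X_\mu=\overline C^{I_\mu}$ in the Segre embedding, and $U=C^6$. Let $\chi_1,\dots,\chi_6$ be the coordinates of $M:G^6\to G^3=\mathbb G_m^6$. Let $\mathcal X\subset X\times\mathbb P^6$ be the closure of the graph of $[1:\chi_1:\dots:\chi_6]$. Let $\mathcal M$ be the pull-back of $\mathcal O_{\mathbb P^6}(1)$, and put $\mathcal P=\mathcal N_a\otimes\mathcal M$.

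Since $\mathcal K$ is bounded, we can write $\chi_l=m_l/m_0$, where $m_0,\dots,m_6$ are monomials of multidegree $ka$ and $k$ depends only on $\mathcal K$. Sending the coordinates of $\mathbb P^6$ to the $m_l$ gives an injection $\mathcal M\to\mathcal N_a^k$ that is an isomorphism on $U$.

For $\Xi$, take all products of a monomial of multidegree $a$ with a coordinate of $\mathbb P^6$. For $Z$, take the $3^6$ monomials $\prod_\mu W_\mu^{a_\mu}$, where $W_\mu$ is a Segre coordinate of $X_\mu$. Then hypotheses 1 and 2 hold for a fixed $\nu$, and
$$h(\Xi(x))-h(Z(x))=h([1:\chi_1(x):\dots:\chi_6(x)]).$$
This is zero if $M(x)=1$. It therefore suffices to verify hypothesis 3 with a fixed $\nu$.

**Step 2: corners.** Let $Y=\prod Y_\mu\subset C^6$ contain $x$. Put $d_\mu=\dim Y_\mu$ and $d=\dim Y$. We may assume $d\ge1$. Choose a smooth projective compactification of the smooth locus of each $Y_\mu$, with simple normal crossings boundary, and take their product.

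A *corner* is a point where $d$ boundary components meet. The orders of the twelve coordinates of $G^6$ along a boundary component form a vector in $\mathbb Z^{12}\subset V^6$. To a corner attach the wedge product $\omega\in\bigwedge^d\mathbb Z^{12}$ of its $d$ order vectors. Exactly $d_\mu$ of the components come from the $\mu$-th factor, so
$$(\wedge^dM)\omega=\Big(\prod_\mu a_\mu^{d_\mu}\Big)(\wedge^dN)\omega.$$

Let $\psi_1,\dots,\psi_d$ be characters of $G^6$ whose matrix of orders at the corner has determinant $\Delta\ne0$. After multiplying local analytic coordinates by suitable units, the $\psi_l$ become monomials. Hence some fibre of $(\psi_1,\dots,\psi_d)$ on $Y$ has at least $|\Delta|$ isolated points.

The number of isolated common zeros of $d$ sections of a globally generated line bundle is at most its top self-intersection number. Apply this first to $d$ of the coordinates of $G^6$, and then to $d$ of the $\chi_l$. In the maximum norm, we get
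$$\|\omega\|\le d!\prod_\mu\deg Y_\mu,\qquad\mathcal M^d\cdot\mathcal Y\ge\|(\wedge^dN)\omega\|\prod_\mu a_\mu^{d_\mu}.\tag{18}$$

**Step 3: for every $N\in\mathcal K$, some corner has $(\wedge^dN)\omega\ne0$.** By nondegeneracy, some wedge product of $d$ of the six coordinate functionals on $V_{\mathbb C}^3$ pulls back under $N$ to a nonzero $d$-form $\Psi$ on $Y^{\mathrm{sm}}$. This form is a real linear combination of wedge products of logarithmic differentials of coordinates. Its iterated residue at a corner is, up to sign, a coordinate of $(\wedge^dN)\omega$.

We use Deligne's mixed Hodge structure on $H^d(Y^{\mathrm{sm}},\mathbb C)$ [De, §3.2]. Logarithmic $d$-forms inject into this group, with image the Hodge piece $\mathrm{Fil}^d$. Those with zero residue at every corner lie in the weight piece $W_{2d-1}$. In any mixed Hodge structure,
$$\mathrm{Fil}^d\cap\overline{\mathrm{Fil}^d}\cap W_{2d-1}=0.$$
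The class of $(2\pi\sqrt{-1})^{-d}\Psi$ is real and nonzero. Hence $\Psi$ has a nonzero residue at some corner.

**Step 4: uniformity.** Choose a list $\Omega=(\omega_l)$ of $\binom{12}{d}$ corner vectors, with repetitions allowed, that spans the same space as all the corner vectors. By Step 3 and compactness,
$$g(\Omega):=\min_{N\in\mathcal K}\max_l\|(\wedge^dN)\omega_l\|>0.$$

As a function of an arbitrary real list $\Omega$, $g$ is semialgebraic over $\mathbb Q$. By quantifier elimination, its graph is described by sign conditions on finitely many polynomials in $\mathbb Z[\Omega,z]$, depending only on $\mathcal K$ and $d$. The fibre of the graph over $\Omega$ is a single point. So $g(\Omega)$ is a root of one of these polynomials whose specialization at $\Omega$ is not identically zero.

Our $\Omega$ has integer entries. Cauchy's bound for nonzero roots therefore gives $g(\Omega)\ge c_1\|\Omega\|^{-c_2}$, with $c_1,c_2>0$ depending only on $\mathcal K$. Together with (18), this proves hypothesis 3. ∎

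## 7. No solution can be large

We return to the sequence of forms. Let $S\supset J_0$ be the set of small solutions and $H$ the set of large ones. By §5, $1\le|H|\le3$. We apply Proposition 6 to $x=(P_j)_{j\in J}\in C^6$.

### 7.1. The relation matrix

Put $I_1=S$ and $B_1=1$. After passing to a subsequence, partition $H$ into $I_2,\dots,I_m$ and choose powers of two $B_2,\dots,B_m$ such that
$$T_j\asymp B_\mu\ell\quad(j\in I_\mu,\ \mu\ge2),\qquad B_{\mu+1}/B_\mu\to\infty\quad(1\le\mu<m).$$
Write $B(j)=B_\mu$ for $j\in I_\mu$, and put $a_\mu=B_m/B_\mu$.

Define a matrix $N$ with rows indexed by $J\setminus J_0$ and columns indexed by $J$. Row $j$ has entry $2n_0$ in column $j$, entry $-2n_0\beta_{jk}/B(j)$ in each column $k\in J_0$, and zeros elsewhere. Multiplying the columns in $I_\mu$ by $a_\mu$ gives an integer matrix $M$.

By (12), the real point $P_j^{n_0}\prod_kP_k^{-n_0\beta_{jk}}$ of $G$ has coordinates $\pm1$. Hence
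$$M(x)=1.\tag{19}$$

We may assume that the limits
$$z_j=\lim B(j)^{-1}(p_j/\ell,\,1)\in V\oplus\mathbb R$$
exist. For $j\in S$ we have $z_j=(q_j,1)$. For $j\in H$ of type $i$, the vector $z_j$ is a positive multiple of $(e_i,0)$.

The $z_k$ with $k\in J_0$ form a basis, and the numbers $\beta_{jk}/B(j)$ tend to the coordinates of $z_j$ in this basis. Thus $N$ tends to a matrix $N_\infty$, whose kernel in $V_{\mathbb C}^6$ is
$$\ker N_\infty=\{(\psi(z_j))_{j\in J}\ :\ \psi:V_{\mathbb C}\oplus\mathbb C\to V_{\mathbb C}\text{ linear}\}.\tag{20}$$

### 7.2. Four rank conditions

For $P=[u_1:u_2:u_3]\in\overline C$, put
$$\lambda(P)=\Big\{\sum c_ie_i\in V_{\mathbb C}:\sum u_ic_i=0\Big\}.$$
The map $\lambda:\overline C\to\mathbb P(V_{\mathbb C})$ is an isomorphism, and $\lambda(P)$ is the tangent line of $C$ at $P\in C$. At the boundary point $u_i=0$, its value is $\mathbb Ce_i$.

We may assume that $x$ converges in $\overline C^6$, and we put $\lambda_j^\infty=\lim\lambda(P_j)$. For noncentral $j$ of type $i$, this line is $\mathbb Ce_i$.

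Given a matrix $N$, lines $(\lambda_j)_{j\in J}$ and a subset $I\subset J$, write
$$E_I=\{v\in\ker N:v_j\in\lambda_j\text{ for all }j\in I\}.$$

**Lemma 7.** *There are fixed points $Q_j\in C$ $(j\in S)$ such that the following hold for all $(N,(\lambda_j))$ near $(N_\infty,(\lambda_j^\infty))$.*

- *(A) The projection $\ker N\to V_{\mathbb C}^S$ is injective.*
- *(B) For each $j\in H$, the map $v\mapsto v_j$ is injective on $E_J$.*
- *(C) $\dim E_S\le|H|$.*
- *(D) If $|H|=3$, no nonzero $v\in E_H$ has $v_j\in\lambda(Q_j)$ for all $j\in S$.*

*Proof.* Each condition is a lower bound for a rank, and so is open. It suffices to check them at the limit, using (20). Write $\psi(v,r)=\psi_0(v)+rb$ with $b\in V_{\mathbb C}$. We use two observations.

- If $\psi(z_i)$ and $\psi(z_{i'})$ lie in $\mathbb Ce_i$, then so does $b$, because $z_i$ and $z_{i'}$ span $\mathbb Ce_i\oplus\mathbb C$.
- If $\psi_0$ preserves all three lines $\mathbb Ce_i$, it is a scalar.

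(A) The $z_k$ with $k\in J_0$ form a basis.

(B) The conditions at $1,1',2,2'$ give $b=0$. Those at $1,2,3$ then show that $\psi_0$ is a scalar. If the scalar is nonzero, then $\psi(z_j)\ne0$ for every $j\in H$.

(C) The conditions at $J_0$ define a space of dimension $3$. This settles the case $|H|=3$.

Suppose that $|H|=2$, so $S=J_0\cup\{j\}$. The condition at $j$ lowers the dimension if some $k\in J_0$ has $\beta_{jk}\ne0$ and $\lambda_k^\infty\ne\lambda_j^\infty$. In Case I we have $j=i'$, and such a $k$ exists because $q_{i'}\ne q_i$. In Case II with $j=3$, it exists because $q_3\ne q_0$. In Case II with $j=i'$, take $k=0$. Then $\beta_{j0}=1-t_{i'}/t_i\ne0$, and $\lambda_0^\infty\ne\mathbb Ce_i$ by Lemma 4.

Suppose that $|H|=1$. In Case I, $S$ contains two pairs $\{i,i'\}$, so $b=0$. In Case II, Lemma 4 gives $S=\{0,1,2,3,i'\}$ and $b\in\mathbb Ce_i\cap\lambda_0^\infty=0$. In both cases the conditions at $1,2,3$ make $\psi_0$ a scalar, so $\dim E_S\le1$.

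(D) Here $H$ contains one solution of each type, so $\psi_0$ is a scalar $\kappa$. Choose the $Q_j$ so that the three affine lines $q_j+\lambda(Q_j)$ are pairwise nonparallel and have no common point. This is possible because the $q_j$ are distinct. Then the conditions $\kappa q_j+b\in\lambda(Q_j)$ force $\kappa=0$ and $b=0$. ∎

Choose a box $\mathcal K$ with rational vertices and with $N_\infty$ in its interior, and an open neighbourhood $\mathcal U$ of $\lim x$ in $\overline C^6(\mathbb C)$. Take them so small that Lemma 7 holds for all $N\in\mathcal K$ and all $\lambda_j=\lambda(y_j)$ with $y\in\mathcal U$.

### 7.3. Nondegeneracy

**Lemma 8.** *Far enough along the sequence, $x$ is nondegenerate.*

*Proof.* We may assume $x\in\mathcal U$. Suppose that some $N\in\mathcal K$ and some product $Y\ni x$ violate the definition. Write $Y=Y_1\times Y'$, where $Y_1\subset C^S$ and $Y'\subset C^H$. Then $\ker N$ meets the tangent space of $Y$ nontrivially at every smooth point.

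If $|H|=3$ and $Y_1=C^S$, consider the point $((Q_j),y')$, where $y'$ is a smooth point of $Y'$ near $(P_j)_{j\in H}$. This contradicts (D).

In all other cases, fix a smooth point $y^*\in Y_1$ near $(P_j)_{j\in S}$, and put
$$E=\{v\in\ker N:(v_j)_{j\in S}\in T_{y^*}Y_1\}.$$
Then $\dim E\le2$. This follows from (C) if $|H|\le2$, and from (A) and $\dim Y_1\le2$ if $|H|=3$.

Let $E'$ be the projection of $E$ to $V_{\mathbb C}^H$. By our assumption and (B), the space $E'\cap T_{y'}Y'$ is nonzero at every smooth $y'$ near $(P_j)_{j\in H}$. Again by (B), each of its nonzero vectors has all components nonzero.

On a nonempty analytic open subset of $Y'$, these intersections have constant dimension. After shrinking this subset, there is a nowhere vanishing holomorphic vector field on it with values in $E'$.

Let $(y_j(s))_{j\in H}$ be any integral curve of this field. Each $y_j$ is nonconstant, and its logarithmic derivative spans $\lambda(y_j(s))$. So the $j$-th projection of $E'$ contains infinitely many lines. Consequently $\dim E'=2$, and each projection $\mathrm{pr}_j:E'\to V_{\mathbb C}$ is an isomorphism. By (C), $|H|\ge2$.

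Choose distinct $j,k\in H$, and put $g=\mathrm{pr}_k\circ\mathrm{pr}_j^{-1}$. Let $\gamma$ be the automorphism of $\overline C$ defined by $\lambda(\gamma P)=g\lambda(P)$. Along every integral curve we have $y_k=\gamma(y_j)$.

Consider the $V_{\mathbb C}$-valued rational form $\Theta=\sum_ie_i\,du_i/u_i$ on $\overline C$. Comparing logarithmic derivatives along an integral curve gives $\gamma^*\Theta=g\Theta$ on an open set, and hence on all of $\overline C$. The poles of $\Theta$ are exactly the three points of $\overline C\setminus C$, so $\gamma$ permutes them. An automorphism of a projective line is determined by three points. Therefore $\gamma$ is a permutation of the coordinates $u_1,u_2,u_3$.

The identity $y_k=\gamma(y_j)$ holds on a nonempty analytic open subset of the irreducible variety $Y'$, so it holds on all of $Y'$. In particular $P_k=\gamma(P_j)$. This contradicts Lemma 3(b). ∎

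### 7.4. End of the proof of Theorem 1

Far enough along the sequence, the relation matrix $N$ lies in $\mathcal K$, and $x$ is nondegenerate. The ratios $a_\mu/a_{\mu+1}$ tend to infinity. Each $I_\mu$ contains a noncentral solution, so $\sum_{j\in I_\mu}h(P_j)\to\infty$ by (4).

Proposition 6 now gives $M(x)\ne1$, which contradicts (19). Hence the sequence fixed in §2 does not exist, and Theorem 1 is proved. ∎

## References

[A1] S. Akhtari, *The method of Thue–Siegel for binary quartic forms*, Acta Arith. 141 (2010), 1–31.

[A2] S. Akhtari, *Cubic Thue equations*, Publ. Math. Debrecen 75 (2009); arXiv:0907.3288.

[AMZ] F. Amoroso, D. Masser, U. Zannier, *Bounded height in pencils of finitely generated subgroups*, Duke Math. J. 166 (2017), 2599–2642.

[B] M. A. Bennett, *On the representation of unity by binary cubic forms*, Trans. Amer. Math. Soc. 353 (2001), 1507–1534.

[BG] M. A. Bennett, A. Ghadermarzi, *Extremal families of cubic Thue equations*, J. Théor. Nombres Bordeaux 27 (2015), 389–403.

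[BW] A. Baker, G. Wüstholz, *Logarithmic forms and group varieties*, J. Reine Angew. Math. 442 (1993), 19–62.

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971), 5–57.

[Di] G. A. Dill, *Generalized Vojta–Rémond inequality*, Int. J. Number Theory 16 (2020); arXiv:1811.07784.

[E] J.-H. Evertse, *On the representation of integers by binary cubic forms of positive discriminant*, Invent. Math. 73 (1983), 117–138.

[M] G. Maurin, *Courbes algébriques et équations multiplicatives*, Math. Ann. 341 (2008), 789–824.

[O] R. Okazaki, *Geometry of a cubic Thue equation*, Publ. Math. Debrecen 61 (2002), 267–314.

[R] G. Rémond, *Inégalité de Vojta généralisée*, Bull. Soc. Math. France 133 (2005), 459–495.
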